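# Kodaira energy and adjoint fibrations without flips

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $(V,B)$ be a log terminal variety, put $K(V,B)=K_V+B$, and let $L$ be a big $\mathbb Q$-bundle on $V$. The Kodaira energy
$$\kappa\epsilon(V,B,L)=-\inf\{t\in\mathbb Q \mid K(V,B)+tL\text{ is big}\}$$
is negative exactly when $K(V,B)$ is not pseudo-effective. Fujita [F; (2.2)], extending Batyrev [B], treated this case for $\mathbb Q$-factorial threefolds under a positivity assumption on $L$. He showed that $\kappa\epsilon$ is rational, and that on a birational transform $K(V,B)-\kappa\epsilon L$ comes from an ample $\mathbb Q$-bundle on a variety of smaller dimension. We give a new proof, valid in every dimension. (The statement printed in [F] says "not nef" where "not pseudo-effective" is needed; see (3.6).)

Fujita's proof rests on the existence and termination of log flips. So does its modern form, the Minimal Model Program with scaling (cf. [BCHM], [Ar]). Another route goes through the finite generation of adjoint rings, which Cascini and Lazić prove by a long induction on the dimension (cf. [CaL], [CoL]). On either route the last step is short, and the difficulty lies in the theorems quoted.

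We use none of those theorems. Our tools are resolution of singularities, Kawamata–Viehweg vanishing, textbook properties of multiplier ideals, the negativity lemma and the base point free theorem. The argument involves no extremal rays, no induction on the dimension and no Diophantine approximation.

The tools are recalled in §1. In §2 we construct the Zariski decomposition of a big adjoint divisor directly. We solve one system of linear equations over the function field, and show that at every valuation the coefficient of the positive part is a slope of the Newton polygon of the solution. This is the new step, and finite generation follows from it. In §3 we read off the Kodaira energy and the fibration from a set of generators.

Several ideas are borrowed. Specializing a divisor which is very singular at a general point, and controlling the limit by an extension theorem, is the method of Angehrn and Siu [AS]. Our use of it was suggested by the bounds for Cartier indices in [HQZ]. Jets on a $\mathbb P^1$-bundle also occur, for another purpose, in OpenAI's non-vanishing argument (see [HJL]). The passage from a Zariski decomposition to finite generation is due to Kawamata [Ka] and Moriwaki [M], and the bundle trick in (2.7) is adapted from [BCHM; 1.1.9]. Steps (3.3) and (3.4) are the rank two case of arguments in [ELMNP], [CoL] and [KKL].

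## §1. Preliminaries

**(1.1)** We work over $\mathbb C$. Varieties are normal and projective, apart from open subsets of such. We represent $\mathbb Q$-bundles by $\mathbb Q$-Cartier divisors and regard sections as rational functions:
$$H^0(X,D)=\{g\in\mathbb C(X)^*\mid \operatorname{div}g+D\ge0\}\cup\{0\},\qquad R(X,D)=\bigoplus_{l\ge0}H^0(X,lD).$$
The ring $R(X,D)$ is finitely generated if $R(X,eD)$ is so for some integer $e>0$. In particular this holds when $D$ is semi-ample.

A *valuation* is real valued and trivial on $\mathbb C$, with $v(0)=\infty$. A *place* is the valuation given by a prime divisor on some birational model.

**(1.2)** We write $\operatorname{ld}(v;X,\Delta)$ for the log discrepancy of a place $v$, that is, the discrepancy plus one. The pair $(X,\Delta)$ is *sub-klt* if all these numbers are positive, and *klt* if moreover $\Delta\ge0$.

The next two notions are those of [F; (1.6), (1.9)]. A pair $(V,B)$ with $B\ge0$ is *log terminal* if all log discrepancies are non-negative and the centre $C$ of every place of log discrepancy zero has the following properties: $C$ is a component of an intersection of $\operatorname{codim}C$ components of $B$ of coefficient one, and at the generic point of $C$ the variety $V$ is smooth and $B$ has normal crossings.

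A $\mathbb Q$-bundle $L$ is *log ample* on $(V,B)$ if it is nef and there is a $\mathbb Q$-Cartier divisor $E\ge0$ such that $L-E$ is ample and $(V,B+E)$ is log terminal.

**(1.3)** Let $X$ be smooth, $\Lambda$ an effective $\mathbb Q$-divisor and $M$ a big integral divisor. We need four standard facts on the multiplier ideals $\mathcal J(\Lambda)$ and $\mathcal J(\|M\|)$ (see [La; 9.2.1, 9.3.5, 9.5.13, 11.1.8, 11.2.4, 11.2.13]).

a) A section of $\mathcal O(Q)$ with zero divisor $G$ lies in $\mathcal O(Q)\otimes\mathcal J(\Lambda)$ if and only if $(X,\Lambda-G)$ is sub-klt.

b) $\mathcal J(\Lambda)$ is trivial at $x$ if $\operatorname{mult}_x\Lambda<1$. It vanishes along a subvariety $Z$ if $\operatorname{mult}_Z\Lambda\ge\operatorname{codim}Z$.

c) $\mathcal J(\|M\|)$ contains $\mathcal J(\Gamma)$ for every effective $\Gamma\sim_{\mathbb Q}M$, and $\mathcal J(\|M\|)^l$ contains the base ideal of $|lM|$.

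d) There is an ample divisor $H$, depending only on $X$, such that $\mathcal O(M+H)\otimes\mathcal J(\|M\|)$ is globally generated.

**(1.4) Lemma.** *Let $Y$ and $S$ be smooth varieties, with $Y$ projective, and let $S_0\subset S$ be a subvariety with generic point $s$. Let $\mathcal D$ be an effective $\mathbb Q$-divisor on $Y\times S$ whose restriction to $Y\times S_0$ is defined and equals $\Lambda\times S_0$. Let $Q$ be a divisor on $Y$ with $Q-K_Y-\Lambda$ ample. Then, after shrinking $S$ around $s$, every $g\in H^0(Y,\mathcal O(Q)\otimes\mathcal J(\Lambda))$, viewed on $Y\times S_0$, extends to a section of $\mathcal O(Q)\otimes\mathcal J(\mathcal D)$ on $Y\times S$.*

*Proof.* This is the usual proof of the restriction theorem [La; 9.5.1]. Shrink $S$ so that it is affine, $Q-K_Y-\mathcal D$ is ample over $S$, and $S_0$ is joined to $S$ by a chain of smooth subvarieties, each a principal divisor in the next. Let $U_1\subset U$ be the products of $Y$ with two consecutive members of the chain. It is enough to extend sections from $U_1$ to $U$.

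Take a log resolution $\sigma:\tilde U\to U$ of $\mathcal D|_U+U_1$, let $\tilde U_1$ be the proper transform of $U_1$, and put
$$\tilde Q=K_{\tilde U}+\lceil\sigma^*(Q-K_U-U_1-\mathcal D|_U)\rceil .$$
Kawamata–Viehweg vanishing over the affine base gives $H^1(\tilde U,\tilde Q)=0$. Hence $H^0(\tilde U,\tilde Q+\tilde U_1)$ maps onto $H^0(\tilde U_1,(\tilde Q+\tilde U_1)|_{\tilde U_1})$. By adjunction, the second space is $H^0(U_1,\mathcal O(Q)\otimes\mathcal J(\mathcal D|_{U_1}))$. The first lies in $H^0(U,\mathcal O(Q)\otimes\mathcal J(\mathcal D|_U))$ because $\tilde U_1\le\sigma^*U_1$. ∎

**(1.5) Base Point Free Theorem** (Kawamata–Shokurov; for this form see [Fn; 2.1, 2.2]). *Let $X$ be smooth and let $\Theta$ be a $\mathbb Q$-divisor with simple normal crossing support and all coefficients $<1$. Let $P$ be a nef integral divisor such that $P-K_X-\Theta$ is nef and big, and such that $H^0(X,kP+\lceil-\Theta\rceil)=H^0(X,kP)$ for all $k\gg0$. Then $P$ is semi-ample.*

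**(1.6)** Let $M$ be an integral divisor on a smooth variety $X$, and let $\pi:Y=\mathbb P(\mathcal O\oplus\mathcal O(M))\to X$. There are disjoint sections $Y_0$, $Y_\infty$ and a rational function $T$ with $\mathbb C(Y)=\mathbb C(X)(T)$ and
$$\operatorname{div}T=Y_0-Y_\infty+\pi^*M,\qquad K_Y=\pi^*K_X-Y_0-Y_\infty .$$
For a divisor $G$ on $X$ and integers $b\le c$ we have
$$H^0(Y,\pi^*G+cY_\infty-bY_0)=\bigoplus_{b\le i\le c}H^0(X,G+iM)\,T^i .$$
If $(X,\Delta)$ is sub-klt and $\eta>0$, then $(Y,\pi^*\Delta+(1-\eta)(Y_0+Y_\infty))$ is sub-klt. To see this, pull the bundle back to a log resolution of $(X,\Delta)$.

## §2. Zariski decomposition

**(2.1) Theorem.** *Let $X$ be smooth, $(X,\Delta)$ klt and $A$ an ample $\mathbb Q$-divisor. If $D=K_X+\Delta+A$ is big, then $R(X,D)$ is finitely generated.*

Put $n=\dim X$ and fix an integer $d>0$ such that $M=dD$ is integral. For a valuation $v$ of $\mathbb C(X)$ set
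$$p(v)=\sup\{-v(g)/l\mid l\ge1,\ 0\ne g\in H^0(X,lM)\}.$$
This is finite, since $p(v)\le v(M)$. We shall find a model of $X$ on which these numbers are the coefficients of a semi-ample $\mathbb Q$-divisor. The point of the next lemma is that $\varepsilon$ depends neither on $Q$ nor on $\Lambda$.

**(2.2) Lemma.** *Let $F$ be a divisor on a smooth variety $Y$, and let $f_1,\dots,f_r\in H^0(Y,F)$ be linearly independent, with zero divisors $F_1,\dots,F_r$. Let $m\ge1$, and let $c_1,\dots,c_r\in\mathbb C(Y)$, not all zero, be such that $\sum c_i(y)f_i$ vanishes to order $\ge m$ at $y$ for general $y\in Y$. Put $t=(\dim Y)/m$. Let $w$ be a valuation of $\mathbb C(Y)$ and $j$ an index with $w(c_j)<w(c_i)$ for all $i\ne j$.*

*Then there is $\varepsilon>0$ with the following property. If $Q$ is a divisor and $\Lambda\ge tF_j$ is a $\mathbb Q$-divisor with $Q-K_Y-\Lambda$ ample, then every $g\in H^0(Y,\mathcal O(Q)\otimes\mathcal J(\Lambda))$ satisfies*
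$$w(g)\ge\varepsilon+\min\{w(f)\mid f\in H^0(Y,Q)\}.$$

*Proof.* Take a smooth projective birational model $S\to Y$ on which $(c_1:\dots:c_r)$ is a morphism to $\mathbb P^{r-1}$. This morphism gives a family $\mathcal F\subset Y\times S$ of members of $|F|$. By assumption, $\mathcal F$ has multiplicity $\ge m$ along the graph of $S\to Y$.

Let $S_0$ be the centre of $w$ on $S$, with generic point $s$. The maximal ideal $\mathfrak m$ of $\mathcal O_{S,s}$ is finitely generated, so $w\ge\varepsilon$ on $\mathfrak m$ for some $\varepsilon>0$. Since $c_i/c_j\in\mathfrak m$ for $i\neq j$, the family $\mathcal F$ restricts to $F_j\times S_0$ over $S_0$.

Now let $Q$, $\Lambda$, $g$ be given, and apply (1.4) to $\mathcal D=t\mathcal F+(\Lambda-tF_j)\times S$. We get a section of $\mathcal O(Q)\otimes\mathcal J(\mathcal D)$ of the form
$$g\otimes1+\sum_k e_k\otimes b_k,\qquad e_k\in H^0(Y,Q),\quad b_k\in\mathfrak m .$$
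The graph has codimension $\dim Y=tm$, so this section vanishes on it by (1.3.b). Thus $g=-\sum b_ke_k$ in $\mathbb C(Y)=\mathbb C(S)$, and the inequality follows. ∎

**(2.3)** We return to (2.1) and make some choices, none of which involves a valuation. Take $H$ as in (1.3.d). Fix an integer $m>n+1$ so large that $A-tH$ is ample for $t=(n+1)/m$, and fix an integer $r>\binom{m+n}{n+1}$.

For $1\le j\le r$, let $h_j$ be a general section of $\mathcal O(jM+H)\otimes\mathcal J(\|jM\|)$, with zero divisor $Z_j\in|jM+H|$. Then
$$(X,\Delta+t(Z_j-j\Gamma))\ \text{ is sub-klt for every effective }\Gamma\sim_{\mathbb Q}M.\tag{2.3.1}$$
Indeed, let $\sigma$ be a log resolution of $\Delta$ and $\mathcal J(\|jM\|)$, on which this ideal becomes $\mathcal O(-E_j)$. Then $\sigma^*Z_j=E_j+Z_j'$, where $Z'_j$ is a general member of a free linear system, and $\sigma^*(j\Gamma)\ge E_j$ by (1.3.c). Hence $\sigma^*(Z_j-j\Gamma)\le Z'_j$. Since $t<1$, Bertini's theorem gives (2.3.1).

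Let $\partial_1,\dots,\partial_n$ be the partial derivatives with respect to a transcendence basis of $\mathbb C(X)$. Consider the linear equations
$$\sum_{j=1}^r a_j\,j^k\,\partial^\beta h_j=0\qquad(k\ge0,\ \beta\in\mathbb Z_{\ge0}^n,\ k+|\beta|<m).\tag{2.3.2}$$
There are $\binom{m+n}{n+1}<r$ of them, so we may fix a non-zero solution $(a_1,\dots,a_r)\in\mathbb C(X)^r$.

**(2.4) Proposition.** *For every valuation $v$ of $\mathbb C(X)$, the minimum of the numbers $v(a_j)-jp(v)$ is attained by at least two indices $j$.*

*Proof.* Write $p=p(v)$, and suppose that only one index $j$ attains the minimum. Let $Y$ be the bundle (1.6), and extend $v$ to $\mathbb C(Y)$ by the Gauss valuation
$$w\Big(\sum g_iT^i\Big)=\min_i\,(v(g_i)+ip).$$
The functions $f_i=h_iT^i$ are independent sections of $\pi^*H+rY_\infty$, with zero divisors
$$F_i=\pi^*Z_i+iY_0+(r-i)Y_\infty .$$
Put $c_i=a_iT^{-i}$. The equations (2.3.2) read $\sum c_i\,(T\partial_T)^k\partial^\beta f_i=0$, so $\sum c_i(y)f_i$ vanishes to order $\ge m$ at a general point $y$. Also $w(c_i)=v(a_i)-ip$. Hence (2.2) applies and gives a number $\varepsilon>0$.

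For $l\ge1$ put
$$\delta(l)=\min\{v(g)+lp\mid g\in H^0(X,lM)\}\in[0,\infty].$$
We claim that
$$\delta(l)\ge\varepsilon+\min_{|i-l|\le r}\delta(i)\qquad\text{for all }l>r.\tag{2.4.1}$$

Let $0\ne g\in H^0(X,lM)$ and put $\Gamma=M+\frac1l\operatorname{div}g\ge0$. Then $gT^l$ is a section of $Q=(l+r)Y_\infty-(l-r)Y_0$, with zero divisor $G=l\pi^*\Gamma+r(Y_0+Y_\infty)$. For a small rational $\eta>0$ set
$$\Xi=\pi^*\Big(\Delta+t(Z_j-j\Gamma)-\tfrac1d\Gamma\Big)+(1-\eta)(Y_0+Y_\infty),\qquad\Lambda=G+\Xi .$$
We check the three conditions in (2.2). First,
$$\Lambda-tF_j=\pi^*\Big(\Delta+\big(l-tj-\tfrac1d\big)\Gamma\Big)+(r+1-\eta-tj)Y_0+\big(r+1-\eta-t(r-j)\big)Y_\infty$$
is effective, because $t<1$ and $l\ge r+1$. Second, $\frac1d\Gamma\sim_{\mathbb Q}K_X+\Delta+A$ and $Z_j-j\Gamma\sim_{\mathbb Q}H$, so
$$Q-K_Y-\Lambda\sim_{\mathbb Q}-K_Y-\Xi\sim_{\mathbb Q}\pi^*(A-tH)+\eta(Y_0+Y_\infty),$$
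which is ample for small $\eta$. Third, $(Y,\Xi)$ is sub-klt by (2.3.1) and (1.6), so $gT^l$ is a section of $\mathcal O(Q)\otimes\mathcal J(\Lambda)$ by (1.3.a).

Since $H^0(Y,Q)=\bigoplus_{|i-l|\le r}H^0(X,iM)T^i$, the conclusion of (2.2) is $v(g)+lp\ge\varepsilon+\min_{|i-l|\le r}\delta(i)$. This proves (2.4.1).

By induction on $k$, (2.4.1) gives $\delta(l)\ge k\varepsilon$ for all $l>kr$. Thus $\liminf\delta(l)/l\ge\varepsilon/r$. On the other hand, $\inf\delta(l)/l=0$ by the definition of $p$, and $\delta(kl)\le k\delta(l)$ by taking powers. So $\liminf\delta(l)/l=0$, a contradiction. ∎

**(2.5)** Let $\Psi$ be the finite set of functions $(a_i/a_j)^{r!/(i-j)}$ with $i>j$ and $a_ia_j\ne0$. By (2.4),
$$\text{for every valuation }v\text{ there is }u\in\Psi\text{ with }p(v)=v(u)/r!.\tag{2.5.1}$$
Choose a resolution $\rho:X'\to X$ on which every quotient $u/u'$ of elements of $\Psi$ defines a morphism to $\mathbb P^1$. We also require that one simple normal crossing divisor $\Sigma$ contain the exceptional divisors and the supports of $\rho^*\Delta$, $\rho^*M$ and all $\operatorname{div}u$. Put
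$$P=\sum_E p(\operatorname{ord}_E)\,E,$$
where $E$ runs over the prime divisors of $X'$. By (2.5.1), $r!P$ is an integral divisor supported in $\Sigma$. The definition of $p$ gives
$$N:=\rho^*M-P\ge0,\qquad H^0(X',lP)=H^0(X,lM)\quad\text{for all }l\ge1.\tag{2.5.2}$$
In particular $P$ is big. We show that it is nef.

Fix a closed point $x\in X'$ and local coordinates $z_1,\dots,z_n$ such that $\Sigma\subset\{z_1\cdots z_n=0\}$ near $x$. For $\alpha\in\mathbb R_{\ge0}^n$ let $v_\alpha$ be the monomial valuation with $v_\alpha(z_i)=\alpha_i$, and put $q(\alpha)=p(v_\alpha)$. Near $x$, a non-zero $g\in H^0(X,lM)$ is a Laurent monomial times a regular function, so $-v_\alpha(g)$ is a maximum of finitely many linear forms in $\alpha$. Hence $q$ is convex and lower semicontinuous. In particular it is continuous on the open orthant.

The functions $\alpha\mapsto v_\alpha(u)/r!$, for $u\in\Psi$, are linear. On the open orthant two of them agree everywhere or nowhere, because $u/u'$ or its inverse is a unit times a monomial with non-negative exponents. By (2.5.1) and connectedness, $q$ coincides on the open orthant with one of these linear forms, say $\lambda$. At the unit vectors $e_i$, semicontinuity gives $q(e_i)\le\lambda(e_i)$. Therefore
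$$\operatorname{mult}_xP=\sum_i q(e_i)\le\lambda(1,\dots,1)=p(\operatorname{mult}_x).$$
This says that the effective divisors $P+\frac1l\operatorname{div}g$, for $0\neq g\in H^0(X,lM)$ and $l\ge1$, have arbitrarily small multiplicity at $x$.

Since $x$ was arbitrary, (1.3.b) and (1.3.c) show that $\mathcal J(\|kP\|)$ is trivial for every positive multiple $k$ of $r!$. By (1.3.d) there is a fixed divisor $H'$ on $X'$ such that $|kP+H'|$ is free for all these $k$. Hence $P$ is nef.

**(2.6)** Write $K_{X'}+\Delta'=\rho^*(K_X+\Delta)$ and put $\Theta=\Delta'-\frac1dN$. This divisor is supported in $\Sigma$ and has coefficients $<1$. Moreover
$$r!P-K_{X'}-\Theta=\big(r!-\tfrac1d\big)P+\rho^*A$$
is nef and big. Every component of the effective divisor $\lceil-\Theta\rceil$ is $\rho$-exceptional or lies in $\operatorname{Supp}N$. So for large multiples $k$ of $r!$ we have
$$H^0(X',kP+\lceil-\Theta\rceil)\subset H^0(X,kM)=H^0(X',kP).$$
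By (1.5), $r!P$ is semi-ample. In view of (2.5.2), Theorem (2.1) is proved. ∎

**(2.7) Corollary.** *Let $(X,\Delta)$ be klt with $X$ $\mathbb Q$-factorial. Let $A_0$, $A_1$ be ample $\mathbb Q$-divisors, put $M_i=K_X+\Delta+A_i$, and suppose that $M_1$ is big. Then $\bigoplus_{i,j\ge0}H^0(X,m(iM_0+jM_1))$ is finitely generated for some integer $m>0$.*

*Proof.* Take a log resolution $\sigma:\tilde X\to X$ and write $K_{\tilde X}+\tilde\Delta=\sigma^*(K_X+\Delta)+E$, with $(\tilde X,\tilde\Delta)$ klt and $E\ge0$ exceptional. As $X$ is $\mathbb Q$-factorial, there is an exceptional $F\ge0$ with $-F$ $\sigma$-ample. For small rational $\eta>0$, replace $\Delta$ by $\tilde\Delta+\eta F$ and $A_i$ by $\sigma^*A_i-\eta F$. This turns $M_i$ into $\sigma^*M_i+E$ and leaves the ring unchanged, so we may assume that $X$ is smooth.

Choose $m$ with $m\Delta$ and $mA_i$ integral, and form the bundle (1.6) for $M=m(A_1-A_0)$. Our ring is $R(Y,\xi)$, where $\xi=Y_\infty+m\pi^*M_0$. The divisor $\xi'=Y_\infty+m\pi^*A_0$ is the tautological divisor of $\mathcal O(mA_0)\oplus\mathcal O(mA_1)$, so it is ample. For small $\eta>0$,
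$$\tfrac1m\xi=K_Y+\big[\pi^*\Delta+(1-\eta)(Y_0+Y_\infty)\big]+\big[\tfrac1m\xi'+\eta(Y_0+Y_\infty)\big],$$
where the first bracket is a klt boundary and the second is ample. Finally $\xi$ is big, since
$$\xi\sim_{\mathbb Q}(1-\eta)Y_0+m\pi^*(M_1-\eta A_1)+\eta\xi'$$
and $M_1-\eta A_1$ is big. So (2.1) applies. ∎

## §3. Adjoint fibration

**(3.1)** We can now prove Fujita's theorem, with no restriction on the dimension.

**Theorem.** *Let $(V,B)$ be log terminal, with $V$ $\mathbb Q$-factorial and $K(V,B)$ not pseudo-effective. Let $L$ be a big $\mathbb Q$-bundle, and assume that $K(V,B)+aL$ is log ample for some rational $a>0$. Then $\kappa\epsilon=\kappa\epsilon(V,B,L)$ is rational. Moreover, there are a birational map $\varphi:V\dashrightarrow V'$, whose inverse contracts no divisor, and a surjective morphism $\Phi:V'\to W$ with connected fibres, such that the following hold for $B'=\varphi_*B$ and $L'=\varphi_*L$.*

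1) *$W$ is normal and $\dim W<\dim V$.*
2) *$(V',B')$ is log terminal, $L'$ is $\mathbb Q$-Cartier, and $K(V',B')-\kappa\epsilon L'\sim_{\mathbb Q}\Phi^*H$ with $H$ ample on $W$.*
3) *$-K(V',B')$ is $\Phi$-ample.*

In the proof, (3.2)–(3.5), we write $K=K(V,B)$, $D_t=K+tL$ and $\mu=-\kappa\epsilon$. Bigness is an open condition, so $0<\mu<a$ and $D_\mu$ is not big.

**(3.2)** For $s\ge0$ we have $K+s(K+aL)=(1+s)D_{as/(1+s)}$, and $as/(1+s)$ increases through $[0,a)$. Hence the theorem for $K+aL$ implies the theorem for $L$. We may therefore assume that $L$ itself is log ample. Fix $E\ge0$ with $L-E$ ample and $(V,B+E)$ log terminal.

Choose rational numbers $0<t_0<\mu<t_1$ and $0<c<\min(1,t_0)$. The divisors $t_iL-cE=(t_i-c)L+c(L-E)$ are ample. For every place $v$,
$$\operatorname{ld}(v;V,B+cE)=(1-c)\operatorname{ld}(v;V,B)+c\operatorname{ld}(v;V,B+E)\ge0 .$$
Equality forces $\operatorname{ld}(v;V,B)=0$, and hence $v(B)>0$. So for small rational $\eta>0$, the boundary $\Delta=(1-\eta)B+cE$ is klt and the divisors $A_i=t_iL-cE+\eta B$ are ample. Since $D_{t_i}=K_V+\Delta+A_i$, (2.7) shows that
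$$\bigoplus_{i,j\ge0}H^0\big(V,m(iD_{t_0}+jD_{t_1})\big)$$
is finitely generated for some $m>0$.

**(3.3)** Take non-zero homogeneous generators $g_1,\dots,g_b$ of this ring, of non-zero degrees. If $g_k$ has degree $(i,j)$, put
$$s_k=\frac{it_0+jt_1}{i+j},\qquad G_k=D_{s_k}+\frac{\operatorname{div}g_k}{m(i+j)}\ge0 .$$
For rational $t\in[t_0,t_1]$ consider the rational polytope
$$\Pi_t=\Big\{x\in\mathbb R_{\ge0}^b\ \Big|\ \sum x_k=1,\ \sum x_ks_k=t\Big\},$$
and write $G(x)=\sum x_kG_k$. For sufficiently divisible $l$, the space $H^0(V,lD_t)$ is spanned by monomials in the $g_k$. Their zero divisors have the form $lG(x)$ with $x\in\Pi_t$.

Each $s_k$ is at least $\mu$, because $G_k\ge0$ and $L$ is big. On the other hand, $\Pi_t\ne\emptyset$ for every rational $t\in(\mu,t_1]$, because $D_t$ is big. Thus
$$\mu=\min_k s_k\in\mathbb Q .$$

Let $\nu$ be the least $s_k$ greater than $\mu$, and put $\tau=(\mu+\nu)/2$. We claim that
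$$\Pi_\tau\subset\tfrac12(\Pi_\mu+\Pi_\nu).\tag{3.3.1}$$
Indeed, let $x\in\Pi_\tau$. From $\sum x_k(s_k-\mu)=(\nu-\mu)/2$ we see that the $x_k$ with $s_k>\mu$ have sum at most $1/2$. So the $x_k$ with $s_k=\mu$ have sum at least $1/2$, and there is $x'\in\Pi_\mu$ with $x'\le2x$ in every coordinate. Then $2x-x'\in\Pi_\nu$.

**(3.4)** Choose an integer $e>0$ such that, for $t=\mu,\nu$, the divisor $eD_t$ is Cartier and $eG(x)\in|eD_t|$ for every vertex $x$ of $\Pi_t$. Take a resolution $\rho:X\to V$ on which these two linear systems have free moving parts. Write
$$\rho^*D_t=P_t+N_t\qquad(t=\mu,\nu),$$
where $eN_t$ is the fixed part and $|eP_t|$ is free. The inequality $\rho^*G(x)\ge N_t$ holds at the vertices of $\Pi_t$, hence on all of $\Pi_t$.

Put $P=(P_\mu+P_\nu)/2$ and $N=(N_\mu+N_\nu)/2$, so that $\rho^*D_\tau=P+N$. By (3.3.1), $\rho^*G(x)\ge N$ for all $x\in\Pi_\tau$. Therefore
$$H^0(V,lD_\tau)=H^0(X,lP)\quad\text{for sufficiently divisible }l.\tag{3.4.1}$$
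Thus $P$ is big as well as semi-ample. It defines a birational morphism $\psi:X\to V'$ onto a normal variety, with $\psi_*P$ ample and $P=\psi^*\psi_*P$. The map $\varphi=\psi\circ\rho^{-1}$ is the one given by $|lD_\tau|$.

Let $F$ be a prime divisor on $X$ which is $\rho$-exceptional or a component of $N$. For sufficiently divisible $l$ we have
$$H^0(X,lP+F)\subset H^0(V,lD_\tau)=H^0(X,lP).$$
Since $\psi_*P$ is ample, this forces $\psi_*\mathcal O(F)=\mathcal O_{V'}$, so $F$ is $\psi$-exceptional. It follows that $\varphi^{-1}$ contracts no divisor, and that $D_t':=\varphi_*D_t$ equals $\psi_*P_t$ for $t=\mu,\nu$. In particular $D'_\tau=\psi_*P$ is ample.

A curve contracted by $\psi$ has degree zero against both nef divisors $P_\mu$ and $P_\nu$. So the fibrations defined by these two semi-ample divisors factor through $\psi$. Hence $D_\mu'$ and $D_\nu'$ are $\mathbb Q$-Cartier and semi-ample, with pull-backs $P_\mu$ and $P_\nu$. Their linear combinations $K'=K(V',B')$ and $L'$ are then $\mathbb Q$-Cartier too.

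Let $\Phi:V'\to W$ be the fibration defined by $D'_\mu$. Then $W$ is normal, and $K'+\mu L'\sim_{\mathbb Q}\Phi^*H$ with $H$ ample. Since $D_\mu$ is not big, neither is $P_\mu$, so $\dim W<\dim V$. Assertion 3) follows from the identity $-(\tau-\mu)K'=\mu D_\tau'-\tau D_\mu'$.

**(3.5)** It remains to see that $(V',B')$ is log terminal. The divisor $Z=\psi^*L'-\rho^*L$ is $\psi$-exceptional, and $-Z$ is $\psi$-nef because $L$ is nef. By the negativity lemma [KM; 3.39], such a divisor is effective. Since $\rho^*K-\psi^*K'=N+\tau Z$, every place $v$ satisfies
$$\operatorname{ld}(v;V',B')=\operatorname{ld}(v;V,B)+v(N)+\tau v(Z)\ge0 .$$

Suppose that the left side is zero. Then $\operatorname{ld}(v;V,B)=0$ and $v(N_\mu)=0$. Also $v(E)=0$, because $\operatorname{ld}(v;V,B+E)\ge0$. So the centre of $v$ on $V$ meets the open set
$$U=V\setminus\big(\operatorname{Bs}|eD_\mu|\cup\operatorname{Supp}E\big).$$
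Now
$$D_\tau=D_\mu+(\tau-\mu)E+(\tau-\mu)(L-E),$$
and the last term is ample. Hence $|lD_\tau|$ embeds $U$ for sufficiently divisible $l$, that is, $\varphi|_U$ is an open immersion. Thus $(V,B)$ and $(V',B')$ are isomorphic near the generic points of the centres of $v$, and the condition in (1.2) passes from the first pair to the second. This completes the proof of (3.1). ∎

**(3.6)** *Remark.* The hypothesis printed in [F; (2.2)] is that $K(V,B)$ is not nef. The case announced in the introduction of [F], and the one its proof reaches in [F; (2.7)], is $\kappa\epsilon<0$, as in (3.1).

For $\kappa\epsilon>0$ the printed statement can fail. Let $C$ be an elliptic curve. Let $\theta$, $\theta'$ be the ample classes on $C^3$ given by the matrix $3I$ and by a positive definite symmetric integer matrix whose largest eigenvalue $\lambda$ is irrational. Take the double cover of $C^3$ branched along a smooth member of $|2\theta|$, and let $V$ be its blow-up at a point, with exceptional divisor $E$. Omitting pull-backs, $K_V=\theta+2E$ is not nef, and $L=\theta'-\eta E$ is ample for small rational $\eta>0$. For $t\le0$, the divisor $K_V+tL$ is big exactly when $\theta+t\theta'$ is ample. Hence $\kappa\epsilon(V,0,L)=3/\lambda$ is irrational.

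For $\kappa\epsilon=0$ the conclusion does not involve $L$. It is then a case of log abundance, established later for threefolds in [KeMM], and it is proved neither in [F] nor here.

**(3.7)** *Remark.* Our varieties are $V'=\operatorname{Proj}R(V,D_\tau)$ and $W=\operatorname{Proj}R(V,D_\mu)$. Fujita's construction by elementary steps gives a $\mathbb Q$-factorial model. His theorem does not assert this property and our $V'$ need not have it; on the other hand, our $V'$ satisfies 3).
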